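\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\rad}{rad}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Centers and radii of convex subsets of buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed convex subset of a join of spherical buildings of
dimension at most four is a building or has a center. We also construct a
convex subset that is not a building and has radius larger than
$\frac\pi2$, answering a question of Kleiner and Leeb.
\end{abstract}

\maketitle

\section{Introduction}
The strong form of Tits' center conjecture concerns a closed convex subset
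$X$ of a spherical building $G$. It predicts that $X$ is a building or
contains a point fixed by all automorphisms of $G$ preserving $X$. For
subcomplexes of thick buildings this is a theorem \cite{MT,LR,RC}, see also
\cite{MW}. Much less is known about general convex subsets. Some cases
related to invariant theory are treated in \cite{BMR}. Balser and Lytchak
\cite{BL} settled the case $\dim(X)\leq2$. They obtain a \emph{center},
that is, a point fixed by the full isometry group of $X$.

We find centers in higher dimensions. In the first case of the following
theorem the number of factors, and hence the dimension of $X$, is arbitrary.

\begin{thm}\label{main}
Let $X$ be a closed convex subset of a spherical building $G$. Assume one
of the following.
\begin{itemize}
\item[(a)] $G$ is a join of buildings of dimension at most $4$.
\item[(b)] $\dim(X)\leq4$, and no thick irreducible factor of $G$ has type
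$E_8$ or rank at least $60$.
\end{itemize}
Then $X$ is a building or has a center.
\end{thm}

The proof rests on a finite reflection group of rank $\dim(X)+1$ attached
to $X$, its \emph{holonomy group} (Section \ref{secHol}). Theorem
\ref{main} follows from the next result, which holds for every $G$. In
particular, it reduces the conjecture to irreducible buildings.

\begin{thm}\label{reduction}
Assume that the closed convex subset $X\subset G$ is not a building and has
no center. Let $Y\subset X$ be a closed convex subset of least dimension
with these two properties. Then $Y$ is isometric to a convex subset of a
thick irreducible factor of $G$. Its holonomy group is irreducible, and has
type $H_4$ or rank at least $6$.
\end{thm}

\begin{rem}
We do not settle the full conjecture: the two alternatives in Theorem
\ref{reduction} remain open. The restriction on $G$ in Theorem
\ref{main}(b) serves only to exclude holonomy of type $H_4$.
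\end{rem}

Kleiner and Leeb \cite[Question 1.5]{KL06} asked whether a convex subset
that is not a building must have radius at most $\frac\pi2$. By
\cite[Prop.\ 1.4]{BL} this would give a center in every dimension.
Ramos-Cuevas \cite{RC14} confirmed it for subcomplexes in type $A_n$, for
top-dimensional subcomplexes in type $D_n$, and for many fixed point sets.
In general the answer is negative, even under the assumptions of Theorem
\ref{main}.

\begin{thm}\label{example}
Let $G$ be the join of four discrete sets with four points each. There is a
closed convex subset $X\subset G$ of dimension $3$ that is not a building
and satisfies $\rad(X)>\frac\pi2$. It lies in no closed ball of radius
$\frac\pi2$ in $G$.
\end{thm}

\begin{rem}
Joins with spheres give examples in all dimensions $\geq3$. In dimension at
most $1$ the answer is positive \cite{BL06}. We do not decide the question
in dimension $2$.
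\end{rem}

Here is the idea behind Theorem \ref{reduction}. If $X$ has no center, then
every orbit carries a measure that is semistable in the sense of
\cite{KLM}. We add weight to such a measure until it is about to become
unstable. The points that then destabilize it fill a whole face of a Weyl
chamber of the holonomy group, and this face is forced to lie in $X$. So
$X$ contains vertices, although it need not be a subcomplex, and at least
three types of them have no antipode. The orbit of one such vertex gives
the reduction to irreducible holonomy. In ranks $4$ and $5$, apart from
$H_4$, three types suffice to produce a point of root type without
antipode. Such a point yields a center.

Points of root type play a related role for subcomplexes in
\cite{LR,RC,MW}. The use of concave functions to find centers goes back to
\cite{Kempf}, see also \cite{BMR,RC14}.

\section{Preliminaries}
\subsection{Notations}
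We write $d$ for distances and
$\rad(X)=\inf_{x\in X}\sup_{y\in X}d(x,y)$. A subset of a CAT(1) space is
convex if it contains the geodesic between any two of its points at
distance $<\pi$. Convex subsets are assumed non-empty. We refer to
\cite{BH} for CAT(0) and CAT(1) spaces.

\subsection{Buildings and their cones}
Spherical buildings are understood as in \cite[sect.\ 3]{KL97}. As a metric
space, $G$ is the join of a round sphere and of thick irreducible
buildings, its \emph{thick irreducible factors} \cite[sect.\ 3]{KL97}. We
give $G$ this building structure and denote its Weyl group by $W_G$. There
are no thick buildings of type $H_4$ \cite{Tits}.

Let $V$ be the Euclidean cone over $G$, a complete CAT(0) space. Its
apartments are Euclidean spaces with the common origin $0$. Faces are taken
to be relatively open. Any two faces lie in an apartment. Every $x\in V$
has a neighborhood meeting only faces whose closure contains $x$.

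For $x,y\in V$ we compute $\la x,y\ra$ and $x+y$ in an apartment containing
both points. Thus $x+y$ is twice the midpoint of $xy$. This addition is not
associative. We call a function $f$ \emph{superlinear} if it is Lipschitz
and satisfies $f(ty)=tf(y)$ for $t\geq0$ and $f(y+y')\geq f(y)+f(y')$. The
function $\la x,\cdot\ra$ is superlinear, since it is a non-positive
multiple of a Busemann function.

\subsection{Convex subsets}
From now on $X\subset G$ is closed and convex, and $K\subset V$ is the cone
over $X$. It is closed under sums, and the isometries of $X$ act on it. We
use the following known results.

\begin{lem}\label{known}
\leavevmode
\begin{enumerate}
\item $X$ is a building iff each of its points has an antipode in $X$
\textup{\cite[Thm.\ 1.1]{BL06}}.
\item If $\rad(X)\leq\frac\pi2$, then $X$ has a center
\textup{\cite[Prop.\ 1.4]{BL}}.
\item If $\dim(X)\leq2$, then $X$ is a building or has a center
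\textup{\cite[Thm.\ 1.1]{BL}}.
\end{enumerate}
\end{lem}

We call $y\in K$ \emph{opposed} if $y+\hat y=0$ for some $\hat y\in K$. The
next two lemmas are standard.

\begin{lem}\label{ideal}
Let $y,y'\in K$. If $y+y'$ is opposed, then so is $y$.
\end{lem}

\begin{proof}
We may assume that $y$ and $y'$ span a two-dimensional sector. Pass to
directions in $X$. The direction $m$ of $y+y'$ is an inner point of the
geodesic $yy'$ and has an antipode $\hat m$. For $u\neq m$ on $my'$ close
to $m$, the points $m,u,\hat m$ lie in an apartment. So $mu\hat m$ is a
geodesic in $X$. It prolongs $ym$ to a local geodesic of length $>\pi$,
which contains an antipode of $y$.
\end{proof}

\begin{lem}\label{gradient}
For a superlinear function $f$ on $K$ there is some $g\in K$ with
$f(g)=|g|^2$ and $\la g,y\ra\geq f(y)$ for all $y\in K$.
\end{lem}

\begin{proof}
The function $f-\frac12|\cdot|^2$ is uniformly concave and bounded above,
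so it attains its maximum at some $g\in K$. Compare $g$ with the points
$sg$ and $g+ty$.
\end{proof}

\section{A convex subset of large radius}
In this section we prove Theorem \ref{example}. Let $T$ be the union of
four rays, numbered $1,\dots,4$, with a common origin. Then $V=T^4$. For
$z=(z_1,\dots,z_4)\in V$ set $s_{il}(z)=|z_i|$ if $z_i$ lies on the ray
$l$, and $s_{il}(z)=-|z_i|$ otherwise. Put
\[
p_i=s_{ii},\qquad t=100\,(p_1+p_2+p_3+p_4).
\]
These functions are concave. Let $K$ be the closed cone defined by the
following inequalities, for all pairwise distinct indices:
\begin{align}
2.9\,s_{il}-p_l&\leq t,\tag{$A_{il}$}\\
2.9\,(s_{il}+s_{jl})-2p_l&\leq\tfrac53\,t.\tag{$B_{ijl}$}
\end{align}
We call $(A_{il})$ \emph{active} at $z$ if $s_{il}(z)>0$. We call
$(B_{ijl})$ active if both $s_{il}(z)>0$ and $s_{jl}(z)>0$.

\begin{lem}\label{active}
A point that satisfies all inequalities active at it lies in $K$.
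\end{lem}

\begin{proof}
If $p_i<0$, then $z_i$ lies on a ray $m\neq i$, which we call the
\emph{label} of $i$. The inequality $(A_{im})$ is active and reads
\begin{equation}\label{label}
2.9\,|z_i|\leq t+p_m.
\end{equation}

Assume first that $t<0$. Let $u=\max_i(-p_i)>0$ be attained at an index
with label $m$. Then $p_m\geq2.9u-t$. The other three numbers $p_j$ are at
least $-u$ and have sum less than $t-2.9u$. Hence $t>-0.1u$, and each of
them is less than $-0.9u$. By \eqref{label} all three indices have label
$m$. Thus all $z_i$ lie on the ray $m$ and satisfy $|z_i|\geq0.9u$. The
inequalities with $l=m$ are active. In all others the left side is less
than $-u$, so they hold too.

Now let $t\geq0$. Consider an inactive $(A_{il})$, so that $s_{il}=-w$ with
$w=|z_i|$. We may assume that $p_l=-a<0$, and we must show $a\leq t+2.9w$.
Let $m$ be the label of $l$. If $m=i$, the claim follows from
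\eqref{label}. Otherwise let $k$ be the fourth index. Then
$p_m\leq0.01t+a+w-p_k$, and \eqref{label} gives
\begin{equation}\label{first}
1.9a\leq1.01t+w-p_k.
\end{equation}
This suffices if $p_k\geq0$, so let $p_k=-b<0$. If $k$ has label $i$ or
$l$, then $2.9b\leq t+w$, and \eqref{first} suffices again. If $k$ has
label $m$, then $(B_{lkm})$ is active and yields $0.9(a+b)\leq1.69t+2w$.
Adding $0.9$ times \eqref{first} we get $2.61a\leq2.6t+2.9w$. Thus all
inequalities $(A_{il})$ hold.

Finally consider an inactive $(B_{ijl})$, say with $s_{jl}=-w$ and
$w=|z_j|$. Denote its left side by $D$ and set $v=|z_i|$. If $p_l\geq0$,
then $D\leq t$ by $(A_{il})$. So let $p_l=-a<0$, and let $m$ be the label
of $l$. For each of the three possible values of $m$ we have
$p_m\leq0.01t+a+v+w$. Hence
\begin{equation}\label{second}
1.9a\leq1.01t+v+w.
\end{equation}
If $s_{il}=-v$, then $D=2a-2.9(v+w)\leq1.07t$. If $s_{il}=v>0$, then
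$2.9v+a\leq t$ by $(A_{il})$. With \eqref{second} this gives
$6.51a\leq3.929t+2.9w$. Therefore $D\leq t+a-2.9w\leq1.61t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Let $z$ lie on a geodesic between two points of $K$. If $s_{il}(z)>0$, then
the $i$-th component of the geodesic stays in the union of the ray $l$ and
one other ray. So $s_{il}$ is affine on the geodesic. Hence, for every
inequality active at $z$, the right side minus the left side is concave on
the geodesic. It is non-negative at the ends, and so at $z$. By Lemma
\ref{active}, $K$ is convex. Let $X$ be its unit sphere.

By the same lemma $K$ contains the chamber $\{p_1,\dots,p_4\geq0\}$, so
$\dim(X)=3$. The point with all $p_i=1$ is not opposed, since a point with
all $p_i=-1$ violates \eqref{label}. Thus $X$ is not a building.

Set $c=2.9995$. Let $y_l$ be the point whose four coordinates lie on the
ray $l$, the $l$-th at distance $c$ from the origin and the others at
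distance $1$. At $y_l$ we have $t=-0.05$. The active inequalities read
$-0.0995\leq t$ and $-0.199\leq\frac53t$, so $y_l\in K$.

For any $z\in V$, the $i$-th factor contributes at most $(c-3)|z_i|$ to
$\sum_l\la y_l,z\ra$. Hence $\sum_l\la y_l,z\ra\leq-(3-c)|z|$. So for some
fixed $\varepsilon>0$, every point of $G$ has distance at least
$\frac\pi2+\varepsilon$ from the direction of one of the points $y_l$.
\end{proof}

\section{Holonomy of a convex subset}\label{secHol}
We return to an arbitrary $X$. The next proposition provides $K$ with
chambers and retractions that are respected by all isometries of $X$. A
related cell decomposition appears in \cite{BL06}.

\begin{prop}\label{holonomy}
There are a Euclidean space $E$ of dimension $\dim(X)+1$, a finite
reflection group $W$ on $E$ with a closed Weyl chamber $\Delta$, a map
$\theta:K\to\Delta$, and a family of maps $\rho:K\to E$ with the following
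properties. We call the sets $P_\rho=\rho^{-1}(\Delta)$ \emph{cells}.
\begin{enumerate}
\item Each $\rho$ is positively homogeneous and $1$-Lipschitz. Moreover
$\rho y\in W\theta y$ and $|\theta y|=|y|$ for all $y\in K$.
\item $\la z,y\ra=\la\theta z,\rho y\ra$ for all $z\in P_\rho$ and
$y\in K$.
\item Each $z\in K$ has a neighborhood covered by cells containing $z$.
\item Call $y$ \emph{regular} if it lies in a cell $P$ and $\theta y$ is an
interior point of $\theta(P)$. Regular points are dense, and each
$\theta(P)$ has interior points.
\item For $\xi\in\Delta$ the function $y\mapsto\la\xi,\rho y\ra$ is
superlinear.
\item Each isometry $\gamma$ of $X$ permutes the cells. It satisfies
$\theta\gamma=\bar\gamma\theta$ for some $\bar\gamma\in O(E)$ that
normalizes $W$ and preserves $\Delta$.
\item $E$ is a subspace of an apartment, and the elements of $W$ are
restrictions of elements of $W_G$. The points $y$ and $\theta y$ have the
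same $W_G$-type.
\end{enumerate}
\end{prop}

We call $W$ the \emph{holonomy group} of $X$.

\begin{proof}
Call a face of $V$ \emph{leading} if it has maximal dimension among the
faces meeting $K$. Let $\sigma$ be leading, $x\in K\cap\sigma$ and
$y\in K$. For small $t>0$ the point $x+ty$ lies in $\sigma$. Hence, for
every apartment $A\supset\sigma$, the sets $K\cap A$ and $K\cap\sigma$ have
the same linear span $E_\sigma$. The point $y+tx$ lies in a leading face
for all but finitely many $t>0$. So the closures of the leading faces cover
$K$.

Call $x$ \emph{generic} if it lies in the interior of some $K\cap\sigma$,
relative to $E_\sigma$. The generic points form an open dense subset of
$K$. Near such a point, $K$ is an open subset of $E_\sigma$. The local
dimension of $X$ is constant \cite{BL06}, so $\dim E_\sigma=\dim(X)+1$.

The retraction of $V$ centered at a chamber whose closure contains $\sigma$
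restricts to a $1$-Lipschitz map $\rho_\sigma:K\to E_\sigma$. It preserves
norms and is characterized by
\begin{equation}\label{retr}
\la x,y\ra=\la x,\rho_\sigma y\ra\qquad
\text{for }x\in K\cap\bar\sigma,\ y\in K.
\end{equation}
In an apartment containing two leading faces $\sigma,\sigma'$ we have
$E_\sigma=E_{\sigma'}$. This defines a linear isometry
$\tau_{\sigma\sigma'}:E_{\sigma'}\to E_\sigma$, which agrees with
$\rho_\sigma$ on $K\cap\bar\sigma'$.

Fix a leading face $\sigma_0$ and set $E=E_{\sigma_0}$. Let $W$ be the
group of all compositions
$\tau_{\sigma_0\sigma_1}\tau_{\sigma_1\sigma_2}\cdots
\tau_{\sigma_m\sigma_0}$. We transport it to each $E_\sigma$ by the maps
$\tau$. Chart changes are given by $W_G$, so the elements of $W$ are
restrictions of elements of $W_G$. In particular $W$ is finite.

\smallskip\noindent\emph{Reflections.}
Call leading faces $\sigma,\sigma'$ \emph{adjacent} if
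$K\cap\bar\sigma\cap\bar\sigma'$ spans a hyperplane $H\subset E_\sigma$. In
this case \eqref{retr} shows that, for every leading $\sigma''$, the maps
$\tau_{\sigma\sigma''}$ and $\tau_{\sigma\sigma'}\tau_{\sigma'\sigma''}$
have the same orthogonal projection to $H$. So they coincide or differ by
the reflection in $H$, which then belongs to $W$. In particular
\begin{equation}\label{thin}
\rho_\sigma=\tau_{\sigma\sigma'}\rho_{\sigma'}
\quad\text{unless the reflection in $H$ belongs to $W$.}
\end{equation}
Any two leading faces lie in an apartment $A$. A segment in general
position in $K\cap A$ joins them by a chain of adjacent leading faces, and
the maps $\tau$ between these faces are the identity in $A$. By induction
along the chain,
$\tau_{\sigma\sigma'}\tau_{\sigma'\sigma''}=\tau_{\sigma\sigma''}$ holds
for all leading faces, up to a product of reflections in $W$. Thus $W$ is
generated by reflections.

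\smallskip\noindent\emph{The maps $\rho$ and $\theta$.}
An element of $W_G$ fixing a point of $\sigma$ fixes $\sigma$ pointwise. So
$K\cap\sigma$ lies in an open chamber of $W$. For each leading $\sigma$ put
$\rho=w\tau_{\sigma_0\sigma}\rho_\sigma$, where $w\in W$ is chosen such
that $\rho(K\cap\sigma)$ lies in the interior of $\Delta$. For a given $y$,
all the points $\rho y$ lie in one $W$-orbit. Let $\theta y$ be its
representative in $\Delta$. Now (1) and (7) are clear. Since
$K\cap\bar\sigma\subset P_\rho$, so are (3) and (4).

To prove (2), let $z\in P_\rho$ and $x\in K\cap\sigma$. For small $t>0$ the
point $z+tx$ lies in a leading face $\sigma'$ with $z\in\bar\sigma'$. Its
image $\rho z+t\rho x$ lies in the interior of $\Delta$. Thus a chain from
$\sigma$ to $\sigma'$ as above crosses no wall of $W$. By \eqref{thin} we
get $\rho_\sigma=\tau_{\sigma\sigma'}\rho_{\sigma'}$. Now (2) follows from
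\eqref{retr} for $\sigma'$.

By continuity it suffices to check the concavity in (5) along segments in
general position. Such a segment passes through a chain of adjacent leading
faces, and $\rho$ maps it to a broken line. At each break the velocity is
reflected in a wall of $W$, so it jumps by a vector $\alpha$ normal to that
wall. For $x\in K\cap\sigma$ the function
$\la\theta x,\rho(\cdot)\ra=\la x,\cdot\ra$ is concave, hence
$\la\theta x,\alpha\ra\leq0$. Since $\theta x$ is an interior point of
$\Delta$, we get $\la\xi,\alpha\ra\leq0$ for all $\xi\in\Delta$. This
proves (5).

For (6), choose in each leading face $\sigma$ a generic point $x$ such that
$\gamma x$ is generic, say $\gamma x\in\tilde\sigma$. Near $x$ the map
$\gamma$ is a linear isometry $L_\sigma:E_\sigma\to E_{\tilde\sigma}$. By
\eqref{retr} we have $\rho_{\tilde\sigma}\gamma=L_\sigma\rho_\sigma$. So
the maps $L_\sigma$ intertwine the maps $\tau$ and conjugate $W$ to itself.
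Therefore, for each $\rho$ there is some $\tilde\rho$ with
$\tilde\rho\gamma=\bar\gamma\rho$, where $\bar\gamma\in O(E)$ normalizes
$W$ and preserves $\Delta$. It follows that $\gamma P_\rho=P_{\tilde\rho}$
and $\theta\gamma=\bar\gamma\theta$.
\end{proof}

By (1) we have $\la\rho y,\rho y'\ra\geq\la y,y'\ra$. If equality holds,
then $\rho$ is isometric on the geodesic $yy'$. Hence
\begin{equation}\label{add}
\la\rho y,\rho y'\ra=\la y,y'\ra
\quad\Longrightarrow\quad\rho(y+y')=\rho y+\rho y'.
\end{equation}
By (2) this applies whenever $y\in P_\rho$. In particular the cells are
closed convex cones, and $\theta$ is isometric on each of them.

\section{Semistable measures}
\subsection{Existence}
A \emph{measure} on $N\subset K$ is a non-empty finite sum
$\mu=\sum a_j\delta_{y_j}$ with $a_j>0$ and $y_j\in N$. We set
\[
F_\mu=\sum a_j\la y_j,\cdot\ra,\qquad \rho\mu=\sum a_j\rho y_j\in E.
\]
Then $F_\mu(z)=\la\theta z,\rho\mu\ra$ for $z\in P_\rho$. As $\rho$ varies,
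$\rho\mu$ takes only finitely many values. Following \cite{KLM} we call
$\mu$ \emph{semistable} if $F_\mu\leq0$ on $K$.

\begin{lem}\label{exist}
Assume that $X$ has no center. Then every non-empty subset
$N\subset K\setminus\{0\}$ invariant under the isometries of $X$ carries a
semistable measure.
\end{lem}

\begin{proof}
Assume the contrary, and let $K'$ be the smallest closed convex cone
containing $N$. Lemma \ref{gradient}, applied to the functions
$\la u,\cdot\ra$ on $K'$, shows that a measure $\mu$ on $N$ is semistable
as soon as $F_\mu\leq0$ on $K'$.

Let $S\subset N$ be finite. Consider the vectors $a\in\R^S$ for which there
is some $x\in K'$ with $a_y\leq\la x,y\ra$ for all $y\in S$. They form a
convex cone. This cone meets the open positive orthant, since a separating
linear form would be a semistable measure. So there is a unit vector
$x_S\in K'$ with $\la x_S,y\ra>0$ for all $y\in S$.

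Let $f$ be a pointwise limit of a subnet of the functions $\la x_S,\cdot\ra$
on $K'$. It is superlinear and non-negative on $N$, hence non-negative on
$K'$. Apply Proposition \ref{holonomy} to $K'$. On a fixed cell we have
$\la x_S,\cdot\ra=\la\rho x_S,\theta(\cdot)\ra$ with $|\rho x_S|=1$, so $f$
does not vanish identically. Lemma \ref{gradient} now gives a point
$g\neq0$ of $K'$ with $\la g,\cdot\ra\geq0$ on $K'$. By Lemma
\ref{known}(2) the unit sphere of $K'$ has a center. This is a center of
$X$, a contradiction.
\end{proof}

Apply the lemma to an orbit and evaluate $F_\mu$ at a point of the support.
We see that if $X$ has no center, then
\begin{equation}\label{obtuse}
\text{for each $v\in K\setminus\{0\}$ there is an isometry $\gamma$ with }
\la v,\gamma v\ra<0.
\end{equation}

\subsection{Faces}
For $\xi\in\Delta$, let $g=g(\rho,\xi)\in K$ be the point that Lemma
\ref{gradient} assigns to the function $\la\xi,\rho(\cdot)\ra$. For every
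measure $\nu$ we have
\begin{equation}\label{virtual}
|g|^2=\la\xi,\rho g\ra,\qquad|g|\leq|\xi|,\qquad
F_\nu(g)\geq\la\xi,\rho\nu\ra.
\end{equation}
Thus a semistable measure $\mu$ satisfies $\la\xi,\rho\mu\ra\leq0$ for all
$\xi\in\Delta$, even if $\xi$ does not lie in $\theta(P_\rho)$. The case of
equality is what produces new points of $K$.

\begin{lem}\label{real}
Let $\mu$ be a semistable measure with a regular point in its support. If
$\xi\in\Delta$ and $\la\xi,\rho\mu\ra=0$, then $\xi\in\theta(P_\rho)$.
\end{lem}

\begin{proof}
Set $g=g(\rho,\xi)$. The function $h=\la g,\cdot\ra-\la\xi,\rho(\cdot)\ra$
is non-negative, and its integral with respect to $\mu$ is
$F_\mu(g)\leq0$. So $h$ vanishes at a regular point $y_0$, lying in a cell
$P_{\rho_0}$, say. Near $y_0$ we have $\rho=w\theta$ for a fixed $w\in W$.
Hence $h(y)=\la\rho_0g-w^{-1}\xi,\theta y\ra$ for $y\in P_{\rho_0}$ near
$y_0$. Since $\theta y_0$ is an interior point of $\theta(P_{\rho_0})$, we
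conclude that $\rho_0g=w^{-1}\xi$. So $|g|=|\xi|$, and the first equation
in \eqref{virtual} gives $\rho g=\xi$.
\end{proof}

For $z\in K$ let $\phi_z$ be the smallest closed face of $\Delta$
containing $\theta z$. Its span $L_z$ is the fixed space of the stabilizer
$W_z\subset W$ of $\theta z$. Choose $\rho$ with $z\in P_\rho$, and let
$q_zy$ be the orthogonal projection of $\rho y$ to $L_z$.

This does not depend on $\rho$. Indeed, for another choice $\rho'$, the
vectors $\theta z+\varepsilon\rho y$ and $\theta z+\varepsilon\rho'y$ both
lie in $W\theta(z+\varepsilon y)$ by \eqref{add}. For small $\varepsilon$
they therefore differ by an element of $W_z$. We extend $q_z$ linearly to
measures.

\begin{lem}\label{maximal}
Let $\mathcal M$ be a set of measures on $N\subset K$ that contains a
semistable measure and is stable under adding arbitrary measures on $N$.
Then there are a point $z\in K$ and a semistable $\mu\in\mathcal M$ with
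$q_z\mu=0$, such that every measure $\nu$ on $N$ with $q_z\nu=0$ is
semistable.
\end{lem}

\begin{proof}
Consider the pairs $(\mu,z)$ with $\mu\in\mathcal M$ semistable and
$F_\mu(z)=0$, allowing $z=0$. Choose one for which $\dim\phi_z$ is maximal.
If $z\in P_\rho$, the linear form $\la\cdot,\rho\mu\ra$ is non-positive on
$\Delta$ and vanishes at $\theta z$. So it vanishes on $\phi_z$, that is,
$q_z\mu=0$.

Assume that $q_z\nu=0$ and that $\nu$ is not semistable. Set
$\mu_t=\mu+t\nu$, and let $t_0\geq0$ be the largest $t$ for which $\mu_t$
is semistable. For $t>t_0$ the superlinear function $F_{\mu_t}$ vanishes at
$z$ and is positive at some $u$. Hence it is positive at $z+\varepsilon u$,
which for small $\varepsilon$ lies in a cell $P_\rho$ containing $z$. So
$\la\xi,\rho\mu_t\ra>0$ for some $\xi$ from a fixed finite set generating
the cone $\Delta$. There are only finitely many possibilities for
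$(\xi,\rho\mu,\rho\nu)$. Thus the same $\xi$ and $\rho$ work for a sequence
$t\searrow t_0$. Since $\mu_{t_0}$ is semistable, we obtain
\[
\la\xi,\rho\mu_{t_0}\ra=0,\qquad\la\xi,\rho\nu\ra>0.
\]

Set $\eta=\theta z+\varepsilon\xi$ and $g=g(\rho,\eta)$. From
\eqref{virtual} we get $F_{\mu_{t_0}}(g)=0$ and $F_\nu(g)>0$. Moreover
$|g|\leq|\eta|$ and $\la g,z\ra\geq\la\eta,\theta z\ra$, so
\[
d(g,z)^2\leq|\eta|^2-2\la\eta,\theta z\ra+|\theta z|^2
=\varepsilon^2|\xi|^2.
\]
For small $\varepsilon$, therefore, $g$ lies in a cell containing $z$ and
$\phi_g\supset\phi_z$. By maximality $\phi_g=\phi_z$. But then
$F_\nu(g)=\la\theta g,q_z\nu\ra=0$, a contradiction.
\end{proof}

\subsection{Vertices and roots}
Let $E^W$ be the fixed space of $W$. We call $v\in K\setminus\{0\}$ a
\emph{vertex} if $\theta v$ lies on an extreme ray of
$\Delta\cap(E^W)^\perp$. This ray is the \emph{type} of $v$.

\begin{prop}\label{three}
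Assume that $X$ is not a building and that some semistable measure has a
regular point in its support. Then $K$ contains non-opposed vertices of at
least three different types.
\end{prop}

\begin{proof}
Apply Lemma \ref{maximal} with $N=K$ to the set of measures having a
regular point in their support. Write $q=q_z$ and fix a cell
$P_\rho\ni z$. By Lemma \ref{real} we have $\phi_z\subset\theta(P_\rho)$.
So $P_\rho$ contains a vertex of each type that occurs in $\phi_z$. Let
$L_0\subset L_z$ be spanned by $E^W$ and by the types of those of these
vertices that are opposed. Assume that the claim fails. Then
$\dim(L_z/L_0)\leq2$.

We first show that $\rho(K)$ is invariant under translation by the cone
$C=\phi_z+L_0$. For translations by $\phi_z$ this follows from \eqref{add}.
So let $v\in P_\rho$ be a vertex with $v+\hat v=0$, and let $y\in K$ and
$s\geq0$. For large $a$ the point $y'=av+y$ lies in a cell
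$P_{\rho'}\ni v$. Proposition \ref{holonomy}(2) gives
$\rho\hat v=\rho'\hat v=-\theta v$, and then
\[
\la y',\hat v\ra=-\la\theta y',\theta v\ra=-\la y',v\ra
=\la\rho y',\rho\hat v\ra.
\]
By \eqref{add} we obtain $\rho(y'+(a+s)\hat v)=\rho y-s\,\theta v$, as
required.

We have $q\mu=0$, and the regular point in the support of $\mu$ is mapped
by $q$ to an interior point of $q(K)$. Hence $q(K)$ generates $L_z$ as a
convex cone. By Carath\'eodory's theorem in $L_z/L_0$, there are
$y_1,y_2\in K$ such that $-qy_1-qy_2$ is an interior point of $C$ in $L_z$.
After a perturbation, $y_2$ is regular. By the previous paragraph we can
change $y_1$ so that $qy_1+qy_2=0$. Then $\nu=\delta_{y_1}+\delta_{y_2}$ is
semistable, and
\[
|y_1+y_2|^2=F_\nu(y_1+y_2)\leq0.
\]
So the regular point $y_2$ is opposed.

Let $P_{\rho'}$ be a cell such that $\theta y_2$ is an interior point of
its image and $y_2\in P_{\rho'}$. Let $y\in K$ be arbitrary. For small
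$\varepsilon>0$ there is some $x\in P_{\rho'}$ with
$\theta x=\theta y_2-\varepsilon\rho'y$. By \eqref{add} we have
$x+\varepsilon y=y_2$. So $y$ is opposed by Lemma \ref{ideal}. Thus $X$ is
a building, a contradiction.
\end{proof}

The next proof adapts the classical argument that a closed set of roots
without opposite pairs lies in an open half-space, compare
\cite[ch.\ VI, \S1.7]{Bou}.

\begin{prop}\label{roots}
Let $R\subset E$ be an irreducible, reduced, crystallographic root system.
Assume that $R$ is invariant under $W$, and that $\bar\gamma$ permutes the
rays through $R$ for every isometry $\gamma$ of $X$. If some $y\in K$ with
$\theta y\in R$ is not opposed, then $X$ has a center.
\end{prop}

\begin{proof}
Let $N$ be the set of all such points $y$. The set of their positive
multiples is invariant under all isometries. If $X$ has no center, then $N$
carries a semistable measure by Lemma \ref{exist}. Apply Lemma
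\ref{maximal} to the set of all measures on $N$.

For $y\in N$ the vector $q_zy$ is the average of a $W_z$-orbit in $R$, so
it lies in the rational span of $R$. Hence the relation $q_z\mu=0$ implies
one with positive integer coefficients. Choose $y_1,\dots,y_m\in N$, not
necessarily distinct, with $\sum q_zy_j=0$ and with $m\geq1$ minimal. The
measure $\nu=\sum\delta_{y_j}$ is semistable.

For small $\varepsilon>0$ there is a cell $P_\rho$ containing $z$ and
$z+\varepsilon y_1$. Then
\[
0\geq F_\nu(z+\varepsilon y_1)=\varepsilon\sum_j\la\rho y_1,\rho y_j\ra.
\]
So for some $j\neq1$ we have
\[
\la y_1,y_j\ra\leq\la\rho y_1,\rho y_j\ra<0.
\]
By Proposition \ref{holonomy}(2), both numbers are scalar products of two
roots of lengths $|y_1|$ and $|y_j|$. Neither of the two angles is $\pi$,
since $y_1$ is not opposed. Two roots of given lengths can form only one
obtuse angle other than $\pi$. Hence the two numbers are equal.

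By \eqref{add} we get $\rho(y_1+y_j)=\rho y_1+\rho y_j$, and this vector is
a root. By Lemma \ref{ideal} the point $y_1+y_j$ lies in $N$. Replacing
$y_1$ and $y_j$ by their sum contradicts the minimality of $m$.
\end{proof}

\section{The Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{reduction}]
We may assume that $Y=X$. The regular points are preserved by all
isometries. So by Lemma \ref{exist} and Proposition \ref{three}, the cone
$K$ contains non-opposed vertices of three different types.

\smallskip\noindent\emph{The holonomy group is irreducible.}
Write $E=E^W\oplus E_1\oplus\dots\oplus E_r$ with irreducible components
$E_i$, and set $K_i=\theta^{-1}(E_i)$. By \eqref{add} these are closed
convex cones. By Proposition \ref{holonomy} they are pairwise orthogonal
and are permuted by the isometries of $X$. Some $K_i$ contains a
non-opposed vertex, so its unit sphere $X_i$ is not a building.

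Suppose that $X_i$ has a center $c$. Then the orbit of $c$ under the
isometries of $X$ meets each $K_j$ in at most one point. So it consists of
pairwise orthogonal points, contrary to \eqref{obtuse}. Hence $X_i$ has no
center. Since $\dim(X_i)\leq\dim E_i-1$, minimality gives $E=E_i$.

\smallskip\noindent\emph{Passing to a factor.}
Write $V$ as the product of a Euclidean space and of the cones $V_a$ over
the thick irreducible factors. By Proposition \ref{holonomy}(7), the
squared norm of the $V_a$-component is a $W$-invariant quadratic form on
$E$. So it equals $c_a^2|\cdot|^2$ for some $c_a\geq0$. As $E^W=0$, some
$c_a$ is positive. The projection $K\to V_a$ commutes with sums and
multiplies all norms by $c_a$. It is therefore a homothety onto a closed
convex cone. Note also that $W$ is induced by a subgroup of the Weyl group
of $V_a$, acting on a subspace of an apartment of $V_a$.

\smallskip\noindent\emph{Small rank.}
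By Lemma \ref{known}(3) the rank $n$ of $W$ is at least $4$. We have to
exclude the types $A_n$, $B_n$, $D_n$ with $n=4,5$, and the type $F_4$. In
each case we find a non-opposed point that $\theta$ maps to a positive
multiple of a root, in a root system $R$ whose rays are permuted by the
normalizer of $W$. This contradicts Proposition \ref{roots}. We use Lemma
\ref{ideal} and \eqref{add} freely.

\smallskip\noindent\emph{Types $D_4$ and $F_4$.}
Let $R$ be the root system $F_4$. For $D_4$ all four vertex types are
directions of roots, and for $F_4$ two of them are. So one of our three
types is the direction of a root.

\smallskip\noindent\emph{Types $B_4$, $B_5$ and $D_5$.}
Let $R=\{\pm e_i,\ \pm e_i\pm e_j\}$. The vertex types $e_1$ and $e_1+e_2$
are roots. If neither is among our three types, then $n=5$ and there is a
non-opposed $v$ with $\theta v=(1,1,1,1,1)$. Choose a cell $P_\rho\ni v$,
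and choose $\gamma$ as in \eqref{obtuse}. The entries of $\rho(\gamma v)$
are $\pm1$. At least three of them are negative. Not all five are, since
$v$ is not opposed. So $\rho(v+\gamma v)$ is twice a root.

\smallskip\noindent\emph{Types $A_4$ and $A_5$.}
Identify $E$ with $\R^{n+1}$ modulo $(1,\dots,1)$, and let
$R=\{e_i-e_j\}$. The vertex types are given by $\omega_j=e_1+\dots+e_j$ for
$1\leq j\leq n$. Our three types include $\omega_1$ or $\omega_n$, or else
$n=5$ and they include $\omega_3$.

In the last case let $v\in P_\rho$ be non-opposed with $\theta v=\omega_3$,
and choose $\gamma$ as in \eqref{obtuse}. Then
$\rho(\gamma v)=\sum_{i\in I}e_i$ for a set $I$ with three elements, and
\[
\la v,\gamma v\ra=|I\cap\{1,2,3\}|-\tfrac32<0.
\]
The intersection is not empty, since $v$ is not opposed. So it has one
element, and $\rho(v+\gamma v)$ is a root.

Otherwise we may assume by symmetry that $\theta v=\omega_1$ for a
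non-opposed $v$. Choose a non-opposed $u$ with $\theta u=\omega_j$ and $j$
maximal, and choose a cell $P_\rho\ni u$. Suppose that $j<n$. Then all
points $\gamma v$ have type $\omega_1$, so $\rho(\gamma v)=e_i$ for some
$i$. If $i\leq j$, then $\la u,\gamma v\ra>0$. The orbit of $v$ carries a
semistable measure, so $i>j$ for some $\gamma$. But then
$\theta(u+\gamma v)=\omega_{j+1}$, contrary to the choice of $j$. Hence
$j=n$, and $\rho(u+v)=e_i-e_{n+1}$ for some $i$. This vector is not zero,
so it is a root.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $X$ is not a building and has no center. Take $Y$ as in Theorem
\ref{reduction}, and let $G_a$ be the thick irreducible factor found in its
proof. Under either assumption we have $\dim(Y)\leq4$. So the holonomy
group $W$ of $Y$ has rank at most $5$, and therefore has type $H_4$. It is
induced by a subgroup of the Weyl group $W_a$ of $G_a$, acting on a
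subspace $E$ of an apartment. In particular $G_a$ has rank at least $4$,
and $|W|=14400$ divides $|W_a|$.

The Weyl groups of types $F_4$, $E_6$ and $E_7$ have orders not divisible
by $25$. So $G_a$ has type $E_8$, $A_m$, $B_m$ or $D_m$. In the last three
cases $W_a$ permutes a set of at most $2m$ linear forms without a common
non-zero root, namely the coordinates, together with their negatives in
types $B_m$ and $D_m$. Their restrictions to $E$ form a $W$-invariant set
containing a non-zero form. Every non-zero orbit of the group $H_4$ has at
least $120$ elements, so $m\geq60$.

Thus $G_a$ has type $E_8$ or rank at least $60$. This is excluded both in
(a) and in (b).
\end{proof}

\begin{thebibliography}{BMR12}

\bibitem[BL05]{BL}
A.~Balser and A.~Lytchak, \emph{Centers of convex subsets of buildings},
Ann. Global Anal. Geom. \textbf{28} (2005), 201--209.

\bibitem[BL06]{BL06}
A.~Balser and A.~Lytchak, \emph{Building-like spaces},
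J. Math. Kyoto Univ. \textbf{46} (2006), arXiv:math/0410437.

\bibitem[BMR12]{BMR}
M.~Bate, B.~Martin and G.~R\"ohrle, \emph{The strong Centre Conjecture: an
invariant theory approach}, J. Algebra \textbf{372} (2012),
arXiv:1005.3212.

\bibitem[Bou68]{Bou}
N.~Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres IV--VI,
Hermann, 1968.

\bibitem[BH99]{BH}
M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive
curvature}, Springer, 1999.

\bibitem[KLM09]{KLM}
M.~Kapovich, B.~Leeb and J.~Millson, \emph{Convex functions on symmetric
spaces, side lengths of polygons and the stability inequalities for
weighted configurations at infinity}, J. Differential Geom. \textbf{81}
(2009), 297--354.

\bibitem[Kem78]{Kempf}
G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math.
\textbf{108} (1978), 299--316.

\bibitem[KL97]{KL97}
B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric
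spaces and Euclidean buildings}, Publ. Math. IH\'ES \textbf{86} (1997),
115--197.

\bibitem[KL06]{KL06}
B.~Kleiner and B.~Leeb, \emph{Rigidity of invariant convex sets in
symmetric spaces}, Invent. Math. \textbf{163} (2006), 657--676.

\bibitem[LR11]{LR}
B.~Leeb and C.~Ramos-Cuevas, \emph{The center conjecture for spherical
buildings of types $F_4$ and $E_6$}, Geom. Funct. Anal. \textbf{21} (2011),
arXiv:0905.0839.

\bibitem[MT06]{MT}
B.~M\"uhlherr and J.~Tits, \emph{The center conjecture for non-exceptional
buildings}, J. Algebra \textbf{300} (2006), 687--706.

\bibitem[MW13]{MW}
B.~M\"uhlherr and R.~Weiss, \emph{Receding polar regions of a spherical
building and the center conjecture}, Ann. Inst. Fourier \textbf{63} (2013),
479--513.

\bibitem[RC13]{RC}
C.~Ramos-Cuevas, \emph{The center conjecture for thick spherical
buildings}, Geom. Dedicata \textbf{166} (2013), arXiv:0909.2761.

\bibitem[RC14]{RC14}
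C.~Ramos-Cuevas, \emph{Subcomplexes and fixed point sets of isometries of
spherical buildings}, arXiv:1408.3017.

\bibitem[Tit77]{Tits}
J.~Tits, \emph{Endliche Spiegelungsgruppen, die als Weylgruppen auftreten},
Invent. Math. \textbf{43} (1977), 283--295.

\end{thebibliography}
\end{document}
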